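\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\Leb}{Leb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}

\begin{document}

\title[Recurrence and transience over interval exchanges]{The threshold of recurrence for multidimensional ergodic sums over interval exchanges and for periodic translation surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study mean zero $\RR^k$-valued ergodic sums over a typical interval exchange with Lyapunov exponents $1=\theta_1>\theta_2>\dots>\theta_g$. For $k<g$, all functions of bounded variation are recurrent if $\theta_2+\dots+\theta_{k+1}\le1$ (Theorem \ref{rec}). Otherwise typical step functions are transient, including $\ZZ^k$-valued ones with sufficiently many jumps (Theorem \ref{trans}). As a consequence, there are $\ZZ^2$-periodic translation surfaces without drift on which the linear flow is transient in almost every direction (Theorem \ref{surf}, Corollary \ref{plane}).
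\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $T$ be an interval exchange transformation of $I=[0,1)$ with irreducible permutation $\pi$ and length vector $\lambda$, and let $\varphi:I\to\RR^k$ have mean zero (see Section \ref{back} for the definitions). Put
$$S_n\varphi(x)=\varphi(x)+\varphi(Tx)+\dots+\varphi(T^{n-1}x).$$
We call $\varphi$ \emph{recurrent} if $\liminf|S_n\varphi|=0$ almost everywhere, and \emph{transient} if $|S_n\varphi|\to\infty$ almost everywhere.

For $k=1$ and ergodic $T$, recurrence always holds \cite{At}. In geometric terms, a $\ZZ$-periodic translation surface without drift is recurrent in almost every direction \cite{HW}. For $k\ge2$ only sufficient conditions have been available. To our knowledge, it was open whether a $\ZZ^k$-periodic translation surface without drift can fail to be recurrent in a set of directions of positive measure. We show that it can, already for $k=2$, and we locate the threshold.

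Let $g\ge2$ be the genus of $\pi$, and let $1=\theta_1>\dots>\theta_g>0$ be the positive Lyapunov exponents of the Kontsevich--Zorich cocycle. Set $\theta_j=0$ for $j>g$, and
$$\Theta_k=\theta_2+\dots+\theta_{k+1}.$$

\subsection{Recurrence of ergodic sums}

\begin{theo}\label{rec}
Assume that
\begin{equation}\label{R}
\Theta_k<1,\qquad\text{or}\qquad\Theta_k=1\ \text{ and }\ k<g.
\end{equation}
Then, for almost every $\lambda$, every mean zero function $\varphi:I\to\RR^k$ of bounded variation is recurrent.
\end{theo}

\subsection{Transience of ergodic sums}

If $\Theta_k>1$, every small $\delta>0$ satisfies
\begin{equation}\label{delta}
\sum_{j=2}^{k+1}\max(\theta_j-\delta,0)>1.
\end{equation}
A list $c_1,\dots,c_M\in\RR^k$ \emph{contains $M_0$ bases} if there are $M_0$ disjoint sets of indices, each of which gives a basis of $\RR^k$.

\begin{theo}\label{trans}
Let $\delta>0$ satisfy \eqref{delta}. There is $M_0=M_0(\pi,k,\delta)$ such that, for almost every $\lambda$, the property
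\begin{equation}\label{escape}
|S_n\varphi(x)|>n^\delta\quad\text{for almost every $x$ and all $n\ge n_0(x)$}
\end{equation}
holds in the following two cases.
\begin{enumerate}
\item It holds for almost every mean zero $\varphi:I\to\RR^k$ that is constant on the exchanged intervals.
\item Let $\omega:I\to\RR^k$ be any bounded measurable function, and let $c_1,\dots,c_M$ be any list containing $M_0$ bases. It holds for
$$\varphi_\beta=\omega+\sum_{i=1}^Mc_i\one_{[0,\beta_i)}$$
for almost every $\beta$ in $P=\{\beta\in(0,1)^M:\int\varphi_\beta=0\}$, with respect to $(M-k)$-dimensional Lebesgue measure.
\end{enumerate}
\end{theo}

In (2) the values of the function are not perturbed, so they may lie in $\ZZ^k$. This is what the application to surfaces needs.

The mechanism behind (2) comes from Bressaud, Bufetov and Hubert \cite{BBH}. They code a random point by a non-homogeneous Markov chain whose time is the scale. Each occurrence of a fixed block of scales provides two paths with the same endpoints and different contributions, and these fluctuations accumulate. We freeze the orbit and take the \emph{discontinuity} $\beta_i$ as the random point. The two paths then give cancellation in a characteristic function, and this bounds the probability of a return.

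\subsection{Periodic translation surfaces}

Let $\HH$ be a connected component of a stratum of translation surfaces of genus $g\ge2$, with its Masur--Veech measure and its exponents $\theta_j$. As in \cite{HW}, covers may be branched over finitely many points. Drift and the natural measure class on covers are defined in Section \ref{covers}.

\begin{theo}\label{surf}
The following holds for almost every $X\in\HH$.
\begin{enumerate}
\item Under \eqref{R}, on every $\ZZ^k$-cover of $X$ without drift the linear flow is recurrent in almost every direction.
\item Let $\delta>0$ satisfy \eqref{delta}. Consider the $\ZZ^k$-covers of $X$ without drift whose list of local monodromies contains $M_0(\HH,k,\delta)$ bases. For almost every such cover and almost every direction, almost every orbit is at distance at least $ct^\delta$ from its starting point at all large times $t$, for some $c>0$.
\end{enumerate}
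\end{theo}

\begin{cor}\label{plane}
There are $\ZZ^2$-periodic translation surfaces without drift whose linear flow is transient in almost every direction. For $k=2$ and $\HH=\HH^{hyp}(g-1,g-1)$, case (1) of Theorem \ref{surf} applies if $g\le3$, and case (2) applies if $g\ge4$.
\end{cor}

For $k=2$, and whenever $k<g$, exactly one of the conditions \eqref{R} and $\Theta_k>1$ holds. Two cases are not treated: $\Theta_k=1$ with $k\ge g$, and, when $\Theta_k>1$, covers with few or no branch points.

\subsection{Historical remarks}

Chevallier and Conze \cite{CC} deduce recurrence from a growth bound $o(n^{1/k})$. With Zorich's deviation estimates \cite{Zo2}, this gives recurrence over typical interval exchanges when $k\theta_2<1$. Conze and Fr\k{a}czek \cite{CF} use this condition for interval exchanges of periodic type. It is more restrictive than \eqref{R}, and for $k=2$ it fails in every component listed in Corollary \ref{plane}.

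Avila and Hubert \cite{AH} gave a geometric criterion for recurrence of $\ZZ^k$-covers and applied it to the periodic wind-tree model. That model is recurrent in almost every direction although its diffusion rate is $2/3$ \cite{DHL}, so fast diffusion alone does not imply transience. Delecroix \cite{De} found divergent directions in the same model; they form a null set. Transient cocycles over special rotations of the two-torus are discussed in \cite{CC,CC2}. Step functions with random discontinuities were used by Chaika and Robertson \cite{CR} to prove ergodicity for $k=1$.

Besides \cite{BBH}, we borrow several ideas. Lemma \ref{pigeon} is a form of the counting argument behind \cite{CC}. Lemma \ref{correct} is the correction procedure of \cite{Zo2,MMY}. The critical case uses Veech's rigidity towers \cite{Ve2}. Section \ref{dev} is a first moment estimate with singular values, in the spirit of Falconer \cite{Fa}. The product bound for twisted integrals and the Erd\H{o}s--Kahane count in Section \ref{markov} follow the method of Bufetov and Solomyak \cite{BS}.

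\subsection{Organization of the paper}

Section \ref{back} collects the known facts that we use. Section \ref{sec-rec} proves Theorem \ref{rec}. Section \ref{dev} shows that an orbit segment is rarely close to being equidistributed. Section \ref{markov} turns this into Theorem \ref{trans}. Theorem \ref{surf} is deduced in Section \ref{sec-surf}. Section \ref{ex} contains examples and the proof of Corollary \ref{plane}.

\section{Background}\label{back}

Vectors carry the Euclidean norm and linear maps the operator norm. Singular values are denoted by $s_1\ge s_2\ge\cdots$, and $e(t)=e^{2\pi it}$. Unless stated otherwise, constants $C,c>0$ may depend on $\lambda$ and on the function under study, but not on the time or the scale.

\subsection{Interval exchanges and towers}

We refer to \cite{Yo} for this subsection. The map $T$ exchanges $d$ intervals $I_\alpha$, whose lengths form a point $\lambda$ of the open simplex $\Delta$. Their orders before and after the exchange are $\pi_t$ and $\pi_b$. On $I_\alpha$ we have $Tx=x+(\Omega\lambda)_\alpha$, where $\Omega$ is the antisymmetric matrix of rank $2g$ given by
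\begin{equation}\label{Omega}
(\Omega v)_\alpha=\sum_{\pi_b(\alpha')<\pi_b(\alpha)}v_{\alpha'}-\sum_{\pi_t(\alpha')<\pi_t(\alpha)}v_{\alpha'}.
\end{equation}

For almost every $\lambda$, the map $T$ is ergodic and Rauzy--Veech induction defines an infinite path in the Rauzy diagram. At \emph{stage} $r$, that is after $r$ arrows, we have the first return map $T_r$ to an interval $I^{[r]}$ with left endpoint $0$. It exchanges intervals $I^{[r]}_\alpha$ of lengths $\lambda^{[r]}_\alpha$. The images of $I^{[r]}_\alpha$ before its return are the \emph{floors} of the \emph{tower} $\alpha$. The floors of a stage partition $I$, and these partitions refine each other. A \emph{pass} is an orbit segment going once from the bottom to the top of a tower.

Let $\gamma$ be the path from stage $r$ to stage $r'$. A pass through the tower $\alpha$ of stage $r'$ is a concatenation of passes of stage $r$, in an order that depends only on $\gamma$. Let $(B_\gamma)_{\alpha\alpha'}$ be the number of those that go through the tower $\alpha'$. Then $B_\gamma\in SL(d,\ZZ)$ and $\lambda^{[r]}=B_\gamma^t\lambda^{[r']}$. The set of $\lambda$ whose path begins with $\gamma$ is the \emph{cylinder} $\Delta\cap B_\gamma^t\RR_{>0}^d$.

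\subsection{An acceleration}\label{acc}

Fix a loop $\gamma_*=\gamma_1\gamma_2\gamma_3$, where the $\gamma_i$ are loops at $\pi$ whose matrices have all entries at least $2$. We require that two occurrences of $\gamma_*$ never overlap. This is arranged by starting $\gamma_1$ with a long loop of top arrows and ending $\gamma_3$ with a long loop of bottom arrows.

\emph{Level} $0$ is stage $0$, and level $m$ is the stage at which the $m$-th occurrence of $\gamma_*$ ends. Objects of level $m$ carry the superscript $(m)$. Let $Z_m$ be the matrix from level $m$ to level $m+1$, and $B_m=Z_{m-1}\cdots Z_0$. Let $\F_m$ be the $\sigma$-algebra on $\Delta$ generated by the path up to level $m$. Let $\mathcal R\lambda\in\Delta$ be the normalization of $\lambda^{(1)}$, so that $Z_m=Z_0\circ\mathcal R^m$.

We use the following results \cite{Ve1,Zo1,Fo,AV}. The map $\mathcal R$ preserves an ergodic probability measure equivalent to Lebesgue measure. The $\F_m$ generate the Borel sets modulo null sets. The function $\log\|Z_0\|$ is integrable, so $\|Z_m\|=e^{o(m)}$ almost surely. For some $L>0$, the positive Lyapunov exponents of $(B_m)$ are $L\theta_1>\dots>L\theta_g$, and they are simple. The same is true on the invariant subspace $\Omega\RR^d$.

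Let $\one=(1,\dots,1)$. The heights of the towers of level $m$ form the vector $h^{(m)}=B_m\one$. Let $N_m$ be the smallest of them. Since $B_{\gamma_*}$ is positive and $\langle h^{(m)},\lambda^{(m)}\rangle=1$,
\begin{equation}\label{heights}
N_m\le h^{(m)}_\alpha\le CN_m,\qquad|I^{(m)}|\le1/N_m,\qquad\log N_m\sim Lm,
\end{equation}
where $C$ depends only on $\gamma_*$. Under Lebesgue measure, the law of $\mathcal R^m\lambda$ given $\F_m$ has density proportional to $p\mapsto\langle h^{(m)},p\rangle^{-d}$. By \eqref{heights}, this density is bounded below uniformly.

We also need Atkinson's theorem \cite{At}. Let $\psi$ be a real integrable function of mean zero over an ergodic probability preserving automorphism, and let $A$ be a measurable set. Then almost every point of $A$ returns to $A$ at infinitely many times at which the ergodic sum of $\psi$ lies in $[-1,1]$.

\subsection{Periodic covers}\label{covers}

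Let $X$ be a compact translation surface with singular set $\Sigma$. Let $p_1,\dots,p_M$ be distinct regular points, and $\Sigma'=\Sigma\cup\{p_1,\dots,p_M\}$. Intersection with a class $\zeta\in H_1(X,\Sigma';\ZZ^k)$ defines a $\ZZ^k$-cover of $X\setminus\Sigma'$. The \emph{local monodromy} $c_i\in\ZZ^k$ is the coefficient of $p_i$ in $\partial\zeta$. The cover is \emph{without drift} if $\hol(\zeta)=\int_\zeta dz\in\CC^k$ vanishes. Its flow is \emph{recurrent} if it is conservative, and \emph{transient} if almost every orbit goes to infinity.

Moving each $p_i$ by a small $z_i\in\CC$ adds $\sum z_ic_i$ to $\hol(\zeta)$. So the covers of $X$ without drift and with given $c_i$ are parametrized by countably many open subsets of $\{z\in\CC^M:\sum z_ic_i=0\}$. ``Almost every cover'' refers to Lebesgue measure on this space.

\section{Proof of Theorem \ref{rec}}\label{sec-rec}

\subsection{A counting criterion}

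\begin{lem}\label{pigeon}
Let $T$ be ergodic. Suppose that for every $\eps>0$ there are arbitrarily large $N$ and sets $\E\subset\RR^k$ of volume at most $\eps N$ with the following property: for $x$ in a set of measure at least $1/2$, the unit balls centred at $S_n\varphi(x)$, $0\le n\le N$, lie in $\E$. Then $\varphi$ is recurrent.
\end{lem}

\begin{proof}
Let $0<\rho<1$ and $A=\{x:|S_n\varphi(x)|>\rho\text{ for all }n\ge1\}$. Suppose that $A$ has measure $a>0$. For large $N$, more than half of the points $x$ visit $A$ at least $aN/2$ times before time $N$. At these times the values $S_n\varphi(x)$ are $\rho$-separated. Hence $\vol\E\ge c\rho^kaN$, which is false for small $\eps$.

Thus $\inf_{n\ge1}|S_n\varphi|=0$ at every point of almost every orbit. Concatenating segments with small sums gives $\liminf|S_n\varphi|=0$.
\end{proof}

\subsection{The range of the sums}

Lift $\lambda$ to a typical point of the natural extension $\widehat{\mathcal R}$ of $\mathcal R$. Let $f_1,\dots,f_d$ be an Oseledets basis of unit vectors at this point, ordered by decreasing exponents. Let $\varphi$ have bounded variation and mean zero.

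\begin{lem}\label{correct}
There is a linear map $W:\RR^k\to\lambda^\perp$ such that the sum of $\langle t,\varphi\rangle$ along any pass through the tower $\alpha$ of level $m$ differs from $(B_mWt)_\alpha$ by at most $e^{o(m)}|t|$.
\end{lem}

\begin{proof}
We may assume $k=1$. The floors of a tower are disjoint intervals, so the sums along two passes through it differ by at most the variation of $\varphi$. Let $w_m\in\RR^d$ be the vector of the averages of these sums at level $m$. Then $\langle w_m,\lambda^{(m)}\rangle=0$. The vectors $u_0=w_0$ and $u_i=w_i-Z_{i-1}w_{i-1}$ satisfy $|u_i|\le e^{o(i)}$.

Let $\Pi_i$ be the projection, at level $i$, onto the unstable Oseledets space along the sum of the other ones. By Oseledets' theorem, for every $\eps>0$,
\begin{align*}
\|B_mB_i^{-1}(1-\Pi_i)\|&\le C_\eps e^{\eps m}&&(i\le m),\\
\|B_mB_i^{-1}\Pi_i\|&\le C_\eps e^{\eps i-L\theta_g(i-m)}&&(i\ge m).
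\end{align*}
So $w=\sum_{i\ge0}B_i^{-1}\Pi_iu_i$ converges, and
$$w_m-B_mw=\sum_{i\le m}B_mB_i^{-1}(1-\Pi_i)u_i-\sum_{i>m}B_mB_i^{-1}\Pi_iu_i$$
has norm at most $e^{o(m)}$. Finally $\langle w,\lambda\rangle=\langle B_mw-w_m,\lambda^{(m)}\rangle\to0$, so $w\in\lambda^\perp$.
\end{proof}

Define an $\F_m$-measurable linear map $Q_m:\RR^d\to(\RR^d)^{m+1}$ by
$$Q_mw=\Big(\big((m-i)\|Z_i\|B_iw\big)_{0\le i<m},\ B_mw\Big).$$
Fix a small $\eps>0$ and consider the ellipsoid
$$\E_m=\{y\in\RR^k:\langle t,y\rangle^2\le|Q_mWt|^2+N_m^{2\eps}|t|^2\text{ for all }t\in\RR^k\}.$$
It contains the unit ball.

\begin{lem}\label{range}
The sum of $\varphi$ along any segment of a pass of level $m$ lies in $C\E_m$. Moreover, with $\Theta_0=0$,
\begin{equation}\label{vol}
\vol\E_m\le C\sum_{i=0}^k\frac{\|\wedge^{i+1}Q_m\|}{N_m}\,N_m^{(k-i)\eps},\qquad
\frac{\|\wedge^{i+1}Q_m\|}{N_m}\le N_m^{\Theta_i+o(1)}.
\end{equation}
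\end{lem}

\begin{proof}
By the prefix-suffix decomposition, the segment is a concatenation of passes of levels $i<m$, with at most $C\|Z_i\|$ passes of level $i$. By Lemma \ref{correct} and the Cauchy--Schwarz inequality, the sum of $\langle t,\varphi\rangle$ along it has modulus at most
$$C\sum_{i<m}\|Z_i\|\,|B_iWt|+e^{o(m)}|t|\le C|Q_mWt|+e^{o(m)}|t|.$$
This is the first assertion.

The semi-axes of $\E_m$ are $(s_j(Q_mW)^2+N_m^{2\eps})^{1/2}$. Hence
$$\vol\E_m\le C\sum_{i=0}^k\|\wedge^i(Q_mW)\|N_m^{(k-i)\eps}.$$
For $w\in\lambda^\perp$ we have $\langle B_m(\one+w),\lambda^{(m)}\rangle=1$, so $|Q_m(\one+w)|\ge N_m$ by \eqref{heights}. Thus $Q_m\one$ is at distance at least $N_m$ from the image of $Q_mW$. Taking exterior products with $Q_m\one$ gives
$$N_m\|\wedge^i(Q_mW)\|\le C\|\wedge^{i+1}Q_m\|.$$
This proves the first inequality in \eqref{vol}. The second one follows from
\begin{equation}\label{wedge}
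\|\wedge^{i+1}Q_m\|\le C\max_{\#J=i+1}\prod_{j\in J}|Q_mf_j|,\qquad|Q_mf_j|\le N_m^{\theta_j+o(1)}.\qedhere
\end{equation}
\end{proof}

\subsection{The case $\Theta_k<1$}

An orbit segment of length at most $N_m$ meets at most two passes of level $m$, so its sum lies in $C\E_m$. If $\Theta_k+k\eps<1$, then $\vol\E_m=o(N_m)$ by \eqref{vol}. Lemma \ref{pigeon} gives recurrence.

\subsection{The case $\Theta_k=1$ and $k<g$}

Here $\theta_{k+1}>\theta_{k+2}\ge0$. Choose $\eps$ with $\Theta_{k-1}+k\eps<1$. Then \eqref{vol} gives
\begin{equation}\label{volcrit}
\vol\E_m\le C\|\wedge^{k+1}Q_m\|/N_m+o(N_m).
\end{equation}

\medskip\noindent{\bf Step 1.} We show that almost surely
\begin{equation}\label{liminf}
\liminf_{m\to\infty}\|\wedge^{k+1}Q_m\|/N_m^2<\infty.
\end{equation}
For $j\le g$, the function $\psi_j=\log|Z_0f_j|$ on the natural extension is integrable, with mean $L\theta_j>0$. Its $m$-th ergodic sum is $\log|B_mf_j|$. By the ergodic theorem,
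$$G=1+\sum_{j\le g}\sum_{l\ge1}l\,\|Z_0\circ\widehat{\mathcal R}^{-l}\|\exp\Big(-\sum_{i=1}^l\psi_j\circ\widehat{\mathcal R}^{-i}\Big)$$
is finite almost everywhere. By construction, $|Q_mf_j|\le(G\circ\widehat{\mathcal R}^m)\,|B_mf_j|$ for $j\le g$.

The function $\psi_2+\dots+\psi_{k+1}-\psi_1$ has mean zero. Apply Atkinson's theorem to it and to the sets $\{G\le a\}$, $a\in\mathbb N$. Almost surely we obtain infinitely many $m$ such that
$$\prod_{j\le k+1}|Q_mf_j|\le C\prod_{j\le k+1}|B_mf_j|\le C|B_mf_1|^2\le CN_m^2.$$
The other products of $k+1$ factors in \eqref{wedge} are $o(N_m^2)$, because $\theta_{k+1}>\theta_{k+2}$. This proves \eqref{liminf}.

\medskip\noindent{\bf Step 2.} Fix a letter $\alpha$ and integers $a,K\ge2$. Consider the events
$$A_m=\{\|\wedge^{k+1}Q_m\|\le aN_m^2\}\in\F_m,\qquad U_m=\{\lambda^{(m)}_\alpha\ge(1-K^{-2})|I^{(m)}|\}.$$
By Section \ref{acc}, $\Leb(U_m\mid\F_m)\ge p_K>0$. So for $m\ge m_0$,
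$$\Leb\Big(\bigcup_{l\ge m_0}(A_l\cap U_l)\ \Big|\ \F_m\Big)\ge p_K\one_{A_m}.$$
By martingale convergence, the left side tends to the indicator of the union. Hence, almost surely, if $A_m$ occurs infinitely often then so does $A_m\cap U_m$. By Step 1, for almost every $\lambda$ there is $a$ such that, for \emph{every} $K$, the event $A_m\cap U_m$ occurs infinitely often.

\medskip\noindent{\bf Step 3.} Take such an $m$, large in terms of $K$. The constants below do not depend on $K$.

The induced map translates $I^{(m)}_\alpha$ by at most $K^{-2}|I^{(m)}|$. By \eqref{heights}, outside a set of measure $C/K$, the first $KN_m$ iterates of $x$ stay in the tower $\alpha$. For such $x$ and $n\le KN_m$, the segment of length $n$ consists of at most two partial passes and at most $K$ passes through this tower.

Since $\langle B_mWt,\lambda^{(m)}\rangle=0$, we have $|(B_mWt)_\alpha|\le2K^{-2}|B_mWt|$. By Lemma \ref{correct}, the complete passes contribute at most $|Q_mWt|+Ke^{o(m)}|t|$ to $|\langle t,S_n\varphi(x)\rangle|$. Together with Lemma \ref{range}, this gives $S_n\varphi(x)\in C\E_m$ for all $n\le KN_m$.

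By \eqref{volcrit}, $\vol\E_m\le CaN_m$. As $K$ is arbitrary, Lemma \ref{pigeon} applies with $N=KN_m$. The conditions imposed on $\lambda$ do not involve $\varphi$, so Theorem \ref{rec} is proved.\qed

\section{Lower bounds for the deviation of orbit segments}\label{dev}

Let $v_n(x)\in\ZZ^d$ count the visits of $x,\dots,T^{n-1}x$ to the intervals $I_\alpha$. We measure the deviation of this segment by
$$D_n(x)=n\dist(\Omega\lambda,\RR\,\Omega v_n(x))\le Cn.$$
For almost every $x$ we have $\Omega v_n/n\to\Omega\lambda\ne0$. Writing distances to lines in terms of the sine of the angle between $\Omega\lambda$ and $\Omega v_n$, we get for large $n$
\begin{equation}\label{compare}
D_n\le2\dist(\Omega v_n,\RR\,\Omega\lambda)\le C\dist(v_n,\RR\lambda).
\end{equation}
Let $\ell(n)$ be the first level $\ell$ with $N_\ell\ge n$. By \eqref{heights}, almost surely $\ell(n)\sim L^{-1}\log n$ and $N_{\ell(n)}=n^{1+o(1)}$.

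\begin{prop}\label{energy}
If $\delta>0$ satisfies \eqref{delta}, then for almost every $(\lambda,x)$,
$$\sum_{n\ge1}\min\big(1,n^\delta/D_n(x)\big)^k<\infty.$$
\end{prop}

\begin{proof}
In this proof constants do not depend on $\lambda$. Let $\theta_2,\dots,\theta_{l+1}$ be the exponents among $\theta_2,\dots,\theta_{k+1}$ that exceed $\delta$. Choose $\eps>0$ with
$$s:=\sum_{j=2}^{l+1}(\theta_j-\delta)-2l\eps>1.$$
For each $n$, the paths up to level $\ell=\ell(n)$ partition $\Delta$, modulo a null set, into cylinders. Call such a cylinder \emph{good} if
$$\max_\alpha h^{(\ell)}_\alpha\le n^{1+\eps},\qquad s_j(B_\ell\Omega)\ge n^{\theta_j-\eps}\quad(2\le j\le l+1).$$
By Oseledets' theorem on $\Omega\RR^d$, almost every $\lambda$ lies in a good cylinder for all large $n$.

Fix a good cylinder and let $H$ be the diagonal matrix of its heights. The linear map $p\mapsto\lambda=B_\ell^tH^{-1}p$ sends $\Delta$ onto the cylinder. Fix $v\in\ZZ^d$, let $\Pi$ be the orthogonal projection with kernel $\RR\,\Omega v$, and put $\Lambda=\Pi\,\Omega B_\ell^tH^{-1}$. By interlacing of singular values,
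$$s_j(\Lambda)\ge s_{j+1}(B_\ell\Omega)\,n^{-1-\eps}\ge n^{\theta_{j+1}-1-2\eps}\qquad(1\le j\le l).$$
The condition $n\dist(\Omega\lambda,\RR\,\Omega v)\le D$ reads $|\Lambda p|\le D/n$. If $p$ satisfies it, so does the whole segment $[0,p]$. The proportion of the cylinder on which it holds is therefore at most
\begin{equation}\label{slab}
C\vol\{p\in\RR^d:|p|\le1,\ |\Lambda p|\le D/n\}\le C\prod_{j=2}^{l+1}Dn^{-\theta_j+2\eps}.
\end{equation}

Now let $x$ lie in a given floor of the tower $\alpha$ of level $\ell$. Since $n\le N_\ell$, the vector $v_n(x)$ is determined by the next tower visited. So it takes at most $d$ values, and these do not depend on the point $\lambda$ of the cylinder. The tower has $h^{(\ell)}_\alpha$ floors, each of length at most $1/h^{(\ell)}_\alpha$. Hence the proportion of pairs $(\lambda,x)$ over the cylinder with $D_n(x)\le D$ is at most $d^2$ times the bound \eqref{slab}.

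For $D=2^in^\delta$ this proportion is at most $C2^{il}n^{-s}$. Since $l\le k$ and $D_n\le Cn$, summing over $0\le i\le C\log n$ shows that the integral of $\min(1,n^\delta/D_n)^k$ over the good cylinders is at most $Cn^{-s}\log n$ for $n\ge2$. These bounds are summable.
\end{proof}

\section{Markov structure and the proof of Theorem \ref{trans}}\label{markov}

\subsection{The phase and its increments}

Fix $\lambda$, $x$ and $n$. For $\beta\in I$ and $\xi,\eta\in\RR$, put
$$F(\beta)=\#\{0\le i<n:T^ix<\beta\},\qquad\Phi(\beta)=\xi F(\beta)+\eta\beta,$$
$$\chi(\xi,\eta)=\int_0^1e(\Phi(\beta))\,d\beta.$$
Then
\begin{equation}\label{sumF}
S_n\varphi_\beta(x)=S_n\omega(x)+\sum_ic_iF(\beta_i).
\end{equation}
The variable $\eta$ will account for the constraint $\int\varphi_\beta=0$.

Let $r$ be a stage at which the permutation is $\pi$. Let $v^{[r]}$ count the visits of $x,\dots,T^{n-1}x$ to the intervals $I^{[r]}_\alpha$, and set
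$$z^{[r]}=\Omega(\xi v^{[r]}+\eta\lambda^{[r]}).$$

\begin{lem}\label{incr}
\begin{enumerate}
\item If $\beta,\beta'$ lie in the base of a tower of height greater than $j\ge0$, then $\Phi(T^j\beta')-\Phi(T^j\beta)$ differs from $\Phi(\beta')-\Phi(\beta)$ by at most $|\xi|$.
\item If $\beta\in I^{[r]}_\alpha$, then $\Phi(T_r\beta)-\Phi(\beta)$ differs from $z^{[r]}_\alpha$ by at most $|\xi|$.
\item If a loop $\gamma$ at $\pi$ leads from stage $r$ to stage $r'$, then $|z^{[r']}-B_\gamma z^{[r]}|\le C\|B_\gamma\||\xi|$, where $C$ depends only on $d$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\beta<\beta'$. The map $T^j$ is a translation on $[\beta,\beta')$. Visits to the image at times in $[0,n)$ correspond to visits to $[\beta,\beta')$ at times in $[-j,n-j)$. Each of the windows $[-j,0)$ and $[n-j,n)$ contains at most one visit to $[\beta,\beta')$.

(2) Let $\nu$ be the counting measure on the points of the segment that lie in $I^{[r]}$. They form a segment of a $T_r$-orbit. So $F(T_r\beta)=\nu[0,T_r\beta)$ differs by at most $1$ from
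$$\nu\big(T_r^{-1}[0,T_r\beta)\big)=\sum_{\pi_b(\alpha')<\pi_b(\alpha)}v^{[r]}_{\alpha'}+\nu\big(I^{[r]}_\alpha\cap[0,\beta)\big).$$
The same expression with $\pi_t$ in place of $\pi_b$ equals $F(\beta)$. We conclude by \eqref{Omega} and $T_r\beta-\beta=(\Omega\lambda^{[r]})_\alpha$.

(3) Sum (2) along the $T_r$-orbit from $\beta$ to $T_{r'}\beta$, and compare with (2) at stage $r'$.
\end{proof}

\subsection{Two paths with the same endpoints}

All floors of a tower of level $m$ are cut in the same way into floors of level $m+1$. So the towers containing a uniformly distributed $\beta$ form a non-homogeneous Markov chain indexed by $m$. The next lemma plays the role of the variance lower bound in \cite[Section 7]{BBH}.

Let $a_m$ be the largest modulus of the average of $e(\Phi)$ over a floor of level $m$. Clearly $|\chi|\le a_0\le a_1\le\dots\le1$. Consider the occurrence of $\gamma_1\gamma_2\gamma_3$ that ends at level $m+1$. Let $r_0$ be the stage at which it starts, and $r_i$ the stage at which $\gamma_i$ ends. Put $z_m=z^{[r_2]}$. Let $q_m\in\ZZ^d$ be a nearest integer vector to $z_m$, and $\rho_m=|z_m-q_m|_\infty\le1/2$.

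\begin{lem}\label{contract}
There are $c_*\in(0,1)$ and $C$, depending only on $\gamma_*$, such that
$$a_m\le(1-c_*\rho_m^2)\,a_{m+1}+C|\xi|.$$
\end{lem}

\begin{proof}
Choose $\alpha$ with $\dist((z_m)_\alpha,\ZZ)=\rho_m$. Take the tower of stage $r_3$ with the longest base. This base has length at least $c|I^{[r_0]}|$, where $c$ depends only on $\gamma_*$. The entries of $B_{\gamma_3}$ are at least $2$, so the tower has two floors in $I^{[r_2]}_\alpha$. Let $J'$ be the lower one. Then $T_{r_2}J'$ is another floor of the same tower.

Since $B_{\gamma_2}$ is positive, $I^{[r_2]}$ is contained in the leftmost exchanged interval of stage $r_1$. Since $B_{\gamma_1}$ is positive, the tower over that interval has a floor inside any given floor $J$ of stage $r_0$. Let $j$ be the height of this floor above the base. Then $J_1=T^jJ'$ and $J_2=T^jT_{r_2}J'$ are distinct floors of level $m+1$. They lie in $J$ and have length at least $c|J|$.

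By Lemma \ref{incr} (1) and (2), the translation from $J_1$ to $J_2$ changes $\Phi$ by $(z_m)_\alpha$, up to $2|\xi|$. Since $|1+e((z_m)_\alpha)|\le2-\rho_m^2$,
$$\Big|\int_{J_1\cup J_2}e(\Phi)\Big|\le\big((2-\rho_m^2)a_{m+1}+4\pi|\xi|\big)|J_1|.$$
The rest of $J$ is a union of floors of level $m+1$. So the average over $J$ obeys the required bound. Every floor of level $m$ is a union of such floors $J$.
\end{proof}

\subsection{Exceptional frequencies}

\begin{prop}\label{EK}
Let $\eps,\delta>0$. There is $\kappa=\kappa(\gamma_*,\eps,\delta)>0$ such that, for almost every $(\lambda,x)$ and all large $n$,
$$\Leb\Big\{\xi:\ |\xi|\le n^{-\delta/2},\ \sup_\eta|\chi(\xi,\eta)|>n^{-\kappa}\Big\}\le\frac{n^\eps}{D_n(x)}.$$
\end{prop}

\begin{proof}
Write $\ell=\ell(n)$. The matrix between the stages defining $z_m$ and $z_{m+1}$ is $Y_m=B_{\gamma_3}^{-1}Z_{m+1}B_{\gamma_3}\in SL(d,\ZZ)$. It satisfies $\|Y_m^{-1}\|\le\|Y_m\|^{d-1}$. Lemma \ref{incr} (3) gives
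\begin{equation}\label{round}
|q_m-Y_m^{-1}q_{m+1}|_\infty\le b_m(\rho_m+\rho_{m+1}+|\xi|),\qquad b_m=C\|Z_{m+1}\|^d,
\end{equation}
where $C\ge1$ depends only on $\gamma_*$. In particular, given $q_{m+1}$, there are at most $(5b_m)^d$ possibilities for $q_m$.

\medskip\noindent{\bf Step 1. Choice of constants.} Fix $\eps'>0$ with $d\eps'+2\eps'/L<\eps$. The sequence $\log(5b_m)$ is stationary, ergodic and integrable. So there is $\tau>0$, independent of $\lambda$, such that the following holds almost surely for large $\ell$. There are at most $e^{\eps'\ell}$ sets $E\subset\{0,\dots,\ell-1\}$ with $\#E\le3\tau\ell$, and each of them satisfies
$$\prod_{m\in E}(5b_m)^d\le e^{\eps'\ell}.$$
For the last point, truncate $\log(5b_m)$ at a large constant and apply the ergodic theorem to the remainder.

Choose $A\ge1$ such that $b_0>A$ has invariant probability less than $\tau$. Put $\rho=1/(4A)$, and take
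$$0<\kappa<\min\big(\eps',\ \delta/2,\ \tau c_*\rho^2/L\big).$$

\medskip\noindent{\bf Step 2. Pairs with cancellation.} Let $|\xi|\le n^{-\delta/2}$. The function $F$ has at most $n$ jumps. So if $|\eta|>n^{1+\eps'}$, then $|\chi|\le(n+1)/(\pi|\eta|)\le n^{-\kappa}$.

If $\rho_m\ge\rho$ for more than $\tau\ell$ indices $m\le\ell$, then Lemma \ref{contract} gives, for large $n$,
$$|\chi|\le e^{-c_*\rho^2\tau\ell}+C(\ell+1)n^{-\delta/2}\le n^{-\kappa}.$$

\medskip\noindent{\bf Step 3. The remaining pairs.} For any other pair $(\xi,\eta)$, the set
$$E=\{m<\ell:\ b_m>A\ \text{ or }\ \rho_m\ge\rho\ \text{ or }\ \rho_{m+1}\ge\rho\}$$
has at most $3\tau\ell$ elements when $n$ is large. For $m\notin E$ the right side of \eqref{round} is less than $1$, so $q_m=Y_m^{-1}q_{m+1}$.

The orbit segment visits $I^{(\ell)}$ at most once, and $|I^{(\ell)}|\le1/n$. Hence $|z_\ell|\le Cn^{\eps'}$. We count the choices of $q_\ell$, of $E$, and of $q_m$ for $m\in E$. As $(\xi,\eta)$ varies over the remaining pairs, $q_0$ takes at most $Cn^{d\eps'}e^{2\eps'\ell}=o(n^\eps)$ values.

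Suppose that $(\xi,\eta)$ and $(\xi',\eta')$ give the same $q_0$. Applying Lemma \ref{incr} (3) from stage $0$ to the stage defining $z_0$, we get
$$|(\xi-\xi')\Omega v_n+(\eta-\eta')\Omega\lambda|\le C.$$
By \eqref{compare}, $|\xi-\xi'|\le C/D_n$. So the exceptional $\xi$ are covered by $o(n^\eps)$ intervals of length $C/D_n$.
\end{proof}

\subsection{Proof of Theorem \ref{trans}}

Choose $\eps>0$ such that $\delta+\eps$ still satisfies \eqref{delta}. Take $\kappa$ from Proposition \ref{EK}, and an integer $M_0\ge2+1/\kappa$. Fix $\lambda$ such that, for almost every $x$, we have \eqref{compare}, Proposition \ref{EK}, and Proposition \ref{energy} with $\delta+\eps$. Fix such an $x$, and put $R=n^\delta$.

We show that, for large $n$, the parameters for which $|S_n\varphi(x)|\le R$ have measure at most
\begin{equation}\label{goal}
C\min\big(1,n^{\delta+\eps}/D_n(x)\big)^k.
\end{equation}
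These numbers are summable. The Borel--Cantelli lemma and Fubini's theorem then give \eqref{escape}.

\medskip\noindent{\bf Case (1).} The coordinates of $\varphi$ are vectors $w_1,\dots,w_k\in\lambda^\perp$, and those of $S_n\varphi(x)$ are $\langle w_i,v_n\rangle$. Restrict each $w_i$ to a fixed ball. The condition $|\langle w_i,v_n\rangle|\le R$ defines a slab of width $2R/\dist(v_n,\RR\lambda)$ in $\lambda^\perp$. So \eqref{goal} follows from \eqref{compare}.

\medskip\noindent{\bf Case (2).} Let $\sigma$ be Lebesgue measure on $P$. Take a Schwartz function $\psi\ge0$ on $\RR^k$ that is at least $1$ on the unit ball and whose Fourier transform is supported in the unit ball. Apply Fourier inversion to $\psi(S_n\varphi_\beta(x)/R)$ and use \eqref{sumF}. This gives
$$\sigma\{\beta:|S_n\varphi_\beta(x)|\le R\}\le CR^k\int_{|t|\le1/R}|G(t)|\,dt,$$
where, for $t\in\RR^k$,
$$G(t)=\int_P\prod_{i=1}^Me\big(\langle c_i,t\rangle F(\beta_i)\big)\,d\sigma(\beta).$$

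Let $\mu_i$ be the image of the complex measure $e(\langle c_i,t\rangle F(b))\,db$ on $(0,1)$ under the map $b\mapsto bc_i$. The convolution of the $k$ measures belonging to one basis is a bounded function with compact support. Solve the equation defining $P$ for the variables of that basis. This shows that $G(t)$ is a fixed constant times the value of $\mu_1*\dots*\mu_M$ at the point $-\int\omega$.

There are at least two disjoint bases, so this convolution is continuous and has an integrable Fourier transform. Hence
$$|G(t)|\le C\int_{\RR^k}\prod_{i=1}^M\big|\chi(\langle c_i,t\rangle,\langle c_i,u\rangle)\big|\,du.$$
Since $|\chi|\le1$, we may keep only the factors belonging to the $M_0$ bases. Apply H\"older's inequality in $(t,u)$ to these $M_0$ groups of factors, and change variables linearly in each group. For large $n$ we obtain
$$\int_{|t|\le1/R}|G(t)|\,dt\le C\Big(\int_{|\xi|\le n^{-\delta/2}}\int_\RR|\chi(\xi,\eta)|^{M_0}\,d\eta\,d\xi\Big)^k.$$

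By Plancherel's theorem, $\int|\chi(\xi,\eta)|^2d\eta=1$ for every $\xi$. By Proposition \ref{EK} and $D_n\le Cn$, the double integral is at most
$$\int_{|\xi|\le n^{-\delta/2}}\sup_\eta|\chi(\xi,\eta)|^{M_0-2}\,d\xi\le\frac{n^\eps}{D_n}+\frac2n\le\frac{Cn^\eps}{D_n}.$$
Since $\sigma(P)$ is finite, \eqref{goal} follows.\qed

\section{Proof of Theorem \ref{surf}}\label{sec-surf}

We use zippered rectangles \cite{Ve1,Yo}. For almost every $X\in\HH$, the vertical flow is a special flow over an interval exchange $T$ of a horizontal segment $I$ issued from a singularity. The roof is constant on the exchanged intervals. The permutation belongs to a finite set, and its exponents are those of $\HH$. A null set of length vectors corresponds to a null set of surfaces.

The Masur--Veech measure is invariant under rotations. So for almost every $X$ and almost every direction, the map $T$ obtained by making this direction vertical satisfies the conclusion of Theorem \ref{rec} or of Theorem \ref{trans}, according to the case. We take the largest $M_0$ over the finite set of permutations. Fix such a surface and direction.

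Consider a cover given by $\zeta$, with no $p_i$ on $I$. For a given cover this excludes only countably many directions. The first return map to the preimage of $I$ is
$$(x,a)\mapsto(Tx,a+\varphi(x)),\qquad a\in\ZZ^k.$$
Here $\varphi(x)$ is the intersection number of $\zeta$ with the loop that follows the flow from $x$ to $Tx$ and returns along $I$. It is a step function.

Since $T$ preserves length, the horizontal parts of these loops cancel on average. So $\int\varphi$ is the flux of the vertical flow through $\zeta$, which is $\pm\operatorname{Re}\hol(\zeta)=0$.

Under \eqref{R}, Theorem \ref{rec} shows that almost every point returns to its own copy of $I$. By Poincar\'e recurrence for the induced map on each copy, the flow is conservative. This proves (1).

For (2), note that for almost every cover each $p_i$ lies in the interior of a rectangle, above a point $\beta_i\in I$. When $x$ crosses $\beta_i$, the loop changes by a small circle around $p_i$. So, up to a common change of sign of the $c_i$,
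$$\varphi=\omega+\sum_ic_i\one_{[0,\beta_i)},$$
where $\omega$ is $\ZZ^k$-valued and constant on the exchanged intervals.

A small displacement $z$ of the branch points keeps $\omega$ fixed and replaces $\beta$ by $\beta+\operatorname{Re}z$. The linear map $z\mapsto\operatorname{Re}z$ sends the complex solutions of $\sum z_ic_i=0$ onto the real ones. So null subsets of $P$ correspond to null sets of covers. By Theorem \ref{trans} (2), almost every cover satisfies \eqref{escape}.

The return times are bounded above and below. The distance between two copies of $I$ is at least a constant times the distance between their labels, up to an additive constant. This gives the stated rate of escape. Finally, Fubini's theorem exchanges ``almost every direction'' and ``almost every cover''.\qed

\section{Specific cases and examples}\label{ex}

\subsection{Hyperelliptic components and the proof of Corollary \ref{plane}}

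Eskin, Kontsevich and Zorich \cite{EKZ} proved that
$$\theta_1+\dots+\theta_g=\frac{g+1}2\qquad\text{on }\HH^{hyp}(g-1,g-1).$$
So the numbers $\theta_2,\dots,\theta_g$ have mean $1/2$. For $g=2$ we get $\Theta_2=1/2$. For $g=3$ we get $\Theta_2=1$, which is the critical case of \eqref{R}. For $g\ge4$ there are at least three such numbers, and they are distinct \cite{AV}. The two largest then have mean greater than $1/2$, so $\Theta_2>1$.

It remains to see that the family of covers in Theorem \ref{surf} (2) is not empty. On $X$, choose pairwise disjoint short oriented segments $s_{j,i}$ avoiding $\Sigma$, for $j=1,2$ and $1\le i\le M_0$, with $\sum_i\hol(s_{j,i})=0$ for each $j$. Take copies of $X$ indexed by $\ZZ^2$ and slit them along these segments. Glue the left side of $s_{j,i}$ in the copy $a$ to its right side in the copy $a+e_j$.

This cover is connected and has no drift. Its local monodromies are $\pm e_1$ and $\pm e_2$, and their list contains $M_0$ bases. Such covers form an open subset of the parameter space of Section \ref{covers}. For $g\ge4$ and almost every $X$, almost all of them are transient in almost every direction.\qed

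\medskip

In these examples, every quotient that is a $\ZZ$-cover of $X$ is recurrent in almost every direction, by \cite{HW}.

\subsection{The discrepancy vector}

Consider the vector $v_n(x)-n\lambda$ of the discrepancies of the exchanged intervals. Each coordinate is recurrent by Atkinson's theorem. Whether the coordinates are small simultaneously depends on the sum of the positive exponents.

If $\theta_1+\dots+\theta_g<2$, Theorem \ref{rec} with $k=d$ gives $\liminf|v_n(x)-n\lambda|=0$ for almost every $(\lambda,x)$. This covers all permutations of genus two.

If $\theta_1+\dots+\theta_g>2$, Proposition \ref{energy} with $k=g-1$ and \eqref{compare} give $\delta>0$ such that $n^{-\delta}|v_n(x)-n\lambda|\to\infty$ for almost every $(\lambda,x)$.

\end{document}
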